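\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsthm,amssymb,times,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\numberwithin{equation}{subsection}
\def\set{\setcounter{equation}{\value{theorem}}\addtocounter{theorem}{1}}
\def\sset{\setcounter{subsubsection}{\value{theorem}}\addtocounter{theorem}{1}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newenvironment{pfclaim}{\noindent{\em Proof of the claim. }}{\hfill$\Diamond$\smallskip}

\def\F{\mathbb F}\def\G{\mathbb G}\def\N{\mathbb N}
\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cC{\mathscr C}\def\cL{\mathscr L}\def\cN{\mathscr N}
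\def\cO{\mathscr O}\def\cP{\mathscr P}\def\cW{\mathscr W}
\def\fm{\mathfrak m}\def\fp{\mathfrak p}
\def\Aut{\mathrm{Aut}}\def\chara{\mathrm{char}\,}
\def\La{\langle}\def\Ra{\rangle}

\begin{document}
\title[A Levelt-Turrittin theorem]{A Levelt-Turrittin theorem in non-archimedean analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
This article continues the study of local monodromy carried out by L.~Ramero in \cite{Ram0}, \cite{Ram1} and \cite{Ram2}. Let $K$ be a complete and algebraically closed non-archimedean field of residue characteristic $p>0$. Let $F$ be a locally constant \'etale sheaf of $\Lambda$-modules of finite type on a punctured disc over $K$, with coordinate $t$, and suppose that $F$ has {\em bounded ramification}, that is, a finite Swan conductor at the origin. The main theorem of \cite{Ram2} says that on a smaller punctured disc, $F$ is a direct sum of subsheaves with a single rational break each. There $K$ has characteristic zero, and $\Lambda$ is a noetherian ind-finite $\Z[1/p]$-algebra containing the $p$-power roots of unity. The theorem does not identify the summands. Even for the summand of break zero, the expected answer, that it becomes constant on a Kummer covering, is left as a conjecture in \cite[\S3.3]{Ram2}.

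Our aim is to determine {\em all} the sheaves with bounded ramification. The answer is theorem \ref{th_main}; it holds for every noetherian $\Z[1/p]$-algebra $\Lambda$, and for $K$ of either characteristic. If $\chara K=0$ and $\Lambda$ contains the $p$-power roots of unity, it reads as follows: $F$ has bounded ramification if and only if, near the origin and after a substitution $t=s^n$, it is a finite direct sum
$$
\bigoplus_{f\in s^{-1}K[s^{-1}]}\cL_\psi\La f\Ra\otimes_\Lambda M_f .
$$
Here the $M_f$ are constant, and $\cL_\psi\La f\Ra$ is the rank one sheaf attached to the covering $\log z=f$. This is the \'etale counterpart of the Levelt-Turrittin decomposition of a formal connection. If $\chara K=p$, then $F$ has bounded ramification if and only if it becomes constant on a finite covering of a small disc, ramified only at the origin.

In characteristic zero we deduce the conjecture on modules of break zero (corollary \ref{cor_zero}), an explicit description of the tensor category $\Lambda[\pi(0)]\text{-}\mathbf{b.Mod}$ of germs with bounded ramification, and a functorial extension of these germs to $\G_m$ (corollary \ref{cor_category}). The latter is the analogue of the Katz-Gabber extension \cite{Kat1} asked for in the introduction of \cite{Ram2}. The decomposition also holds for $\ell$-adic sheaves (corollary \ref{cor_adic}).

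The proof does not use the Fourier transform. Its main step concerns a Galois covering of an annulus: if the highest break is an affine function of the logarithm of the radius, then the last ramification group is {\em normal in the whole monodromy group} (theorem \ref{th_normal}). We show this by reading that group off the reduction of an affinoid family of discs. Bounded ramification forces the highest break to be affine near the origin. The resulting finite normal subgroups then reduce the classification to rank one, where a direct computation is possible.

Several ideas come from elsewhere. We use Huber's Hasse-Arf theorem \cite{Hu2} and the $p$-adic Riemann existence theorem of Gabber and L\"utkebohmert \cite{Lut}. The interpretation of breaks as radii of discs is found in \cite{Tem} and \cite{BP}, and convexity results for conductors in \cite{Ram1} and \cite{Bah}. Theorem \ref{th_normal} is an \'etale version of the decomposition of $p$-adic differential modules by radii of convergence (\cite[Ch.12]{Ked}, \cite{PP}), which suggests another proof for finite coverings in characteristic zero. Our family of discs is modelled on the dilatation of the diagonal of Abbes and Saito \cite{AS}. The reduction to rank one is in the spirit of \cite{Kat2} and \cite{And}; Ramero already observed that his conjecture would give a local monodromy theorem by the method of \cite{And}. He also studied sheaves of rank one in characteristic zero, in \cite{Ram0}.

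Chapter \ref{chap_annuli} deals with coverings of annuli, with no assumption at the ends. Chapter \ref{chap_local} turns to the punctured disc: section \ref{sec_break} refines the break decomposition, section \ref{sec_rank-one} treats rank one, and section \ref{sec_main} proves the main theorem. Section \ref{sec_appl} contains the applications, and examples showing the role of the hypotheses.

\section{\'Etale coverings of annuli}\label{chap_annuli}

\subsection{Torsors and local systems}
In all that follows, $K$ is an algebraically closed field, complete for a non-trivial non-archimedean absolute value, with residue field $k$ of characteristic $p>0$. We set $v:=-\log|\cdot|$ and $\Gamma:=v(K^\times)$. We work with Berkovich's analytic spaces and their \'etale topology \cite{Ber}, and ``affinoid'' means strictly affinoid.

Let $t$ be the coordinate of the affine line. We write $D(a,R)$ for the {\em open} disc with centre $a\in K$ and radius $R$, and for an interval $I\subset\R$ we set
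$$
A(I):=\{v(t)\in I\}.
$$
This is a {\em closed annulus} if $I$ is compact with endpoints in $\Gamma$, and a {\em punctured disc} if $I=\,]\rho_0,+\infty[$. Discs and annuli are simply connected as topological spaces. Every unit on an annulus has the form $ct^mz$, with $c\in K^\times$, $m\in\Z$ and $|z-1|<1$.

\sset\subsubsection{}\label{subsec_torsors}
Let $G$ be a discrete group, and $\pi:X\to U$ an \'etale $G$-torsor over a connected analytic curve. Locally on $U$, the space $X$ is a disjoint union of finite \'etale coverings (cp.\ \cite{deJ}). A connected component of $X$ is a torsor under its stabilizer, which we call the {\em monodromy group}. The stabilizer $G_x$ of any point $x\in X$ is finite. If all the $G_x$ are trivial, $\pi$ is a topological covering and a local isomorphism.

{\em We only consider groups whose finitely generated subgroups are residually finite.} This includes finite groups, abelian groups, and the groups of the next paragraph.

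\sset\subsubsection{}\label{subsec_loc-sys}
The letter $\Lambda$ denotes a commutative noetherian $\Z[1/p]$-algebra. A {\em local system} is a locally constant \'etale sheaf $F$ of $\Lambda$-modules of finite type. Locally constant sheaves on an adic space are overconvergent, so by \cite[\S8.3]{Hu1} these are the same objects as in \cite{Ram2}.

If $M$ is a stalk of $F$, then $\mathrm{Isom}_\Lambda(M,F)$ is an $\Aut_\Lambda(M)$-torsor. We apply to $F$ every notion defined for this torsor. If $G\subset\Aut_\Lambda(M)$ is the monodromy group, the local subsystems of $F$ correspond to the $\Lambda[G]$-submodules of $M$.

A finitely generated subgroup of $\Aut_\Lambda(M)$ is residually finite (Mal'cev). Indeed, it acts faithfully on a finite module $M_0$ over a finitely generated subring of $\Lambda$, and the finite quotients $M_0/\fm^nM_0$, for $\fm$ maximal, separate the elements of $M_0$.

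\begin{lemma}\label{lem_finite-quot}
Let $X\to A$ be a connected $G$-torsor over a closed annulus. Let $\cN$ be the set of normal subgroups $N\subset G$ of finite index such that $X\to X/N$ is a topological covering. Then $G$ is finitely generated, and every finite subset of $G$ maps injectively to $G/N$ for some $N\in\cN$.
\end{lemma}
\begin{proof}
Cover $A$ by finitely many connected affinoids over which $X$ is a disjoint union of finite coverings. Choose one component above each of them, and let $V$ be the union of these. Then $V$ is compact, and its translates form a locally finite closed covering of $X$. Hence $S:=\{g\in G\mid gV\cap V\neq\varnothing\}$ is finite, and it generates $G$ because $X$ is connected. So $G$ is residually finite. Every $G_x$ is conjugate to a subset of $S$; therefore $\cN$ contains every normal subgroup $N$ of finite index with $N\cap S=\{1\}$.
\end{proof}

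Notice that, for $N\in\cN$, the covering $X\to X/N$ is trivial over every disc or annulus contained in $X/N$.

\subsection{The highest break}
In this section and the next, $I$ is an open interval, and $\pi:X\to A(I)$ is a $G$-torsor.

\begin{lemma}\label{lem_ordinary}
There exists a subset $\Sigma\subset I\cap\Gamma$, closed and discrete in $I$, with the following property. For each connected component $J$ of $I\setminus\Sigma$, every connected component of $\pi^{-1}A(J)$ is an open annulus, finite over $A(J)$.
\end{lemma}
\begin{proof}
Cut $A(I)$ into closed annuli. By lemma \ref{lem_finite-quot}, it suffices to treat a finite \'etale covering $X$ of one of them. By semistable reduction \cite{BL}, there is a finite set $V$ of points of type 2 such that $X\setminus V$ is a disjoint union of open discs and open annuli. Put in $\Sigma$ the two endpoints and the values of $v(t)$ on $V$. A component $Z$ of $\pi^{-1}A(J)$ lies in one of these discs or annuli, say $U$. The unit $t$ has non-constant absolute value on $Z$. So $U$ is an annulus, and $Z$ is its subannulus $\{v(t)\in J\}$.
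\end{proof}

\sset\subsubsection{}\label{subsec_ramif}
Let $Z$ be a component of $\pi^{-1}A(J)$, with coordinate $s$ and stabilizer $G_Z$. Since $|t|$ is a non-constant monomial in $|s|$, the finite group $G_Z$ preserves $|s|$. It acts freely on $Z(K)$, so for $g\neq1$ the function $(s\circ g-s)/s$ is a unit. Hence
$$
v\Big(\frac{s\circ g-s}{s}\Big)=l_g(v(t))
$$
for an affine function $l_g:J\to\R_{\geq0}$ with rational slope and constant term in $\Gamma$. We set $l_1:=+\infty$. After enlarging $\Sigma$, the graphs of any two $l_g$ are equal or disjoint. The components $J$ of $I\setminus\Sigma$, and their elements, will be called {\em ordinary}.

The $l_g$ define the lower ramification filtration of $G_Z$ (see \cite[\S2]{Hu2}, or \cite[\S2]{Wew}). Recall that $\{g\mid l_g>0\}$ is a normal $p$-subgroup, with cyclic quotient of order prime to $p$. Let $l$ be the largest of the $l_g$ with $g\neq1$ (and $l:=0$ if $G_Z=1$). The {\em last ramification group} and the {\em highest break} are
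$$
H_Z:=\{g\in G_Z\mid l_g\geq l\}
\qquad\text{and}\qquad
b:=\sum_{g\in G_Z}\min(l,l_g).
$$
Thus $b$ is affine on $J$. Either $b>0$ on $J$ and $H_Z$ is a non-trivial $p$-group, or $b=0$ on $J$ and $H_Z=G_Z$ is cyclic of order prime to $p$.

\begin{lemma}\label{lem_discs}
In the situation of \eqref{subsec_ramif}, let $x\in Z(K)$, $a:=t(x)$ and $\rho:=v(a)$. For $\theta\geq0$ set $\varphi(\theta):=\sum_{g\in G_Z}\min(\theta,l_g(\rho))$.
\begin{enumerate}
\item The component of $\pi^{-1}D(a,|a|e^{-\varphi(\theta)})$ containing $x$ is a disc, with stabilizer $\{g\mid l_g(\rho)>\theta\}$.
\item $R:=|a|e^{-b(\rho)}$ is the largest radius $\leq|a|$ such that $\pi$ is trivial over $D(a,R)$.
\item The boundary point of the sheet through $x$ over $D(a,R)$ has stabilizer $H_Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $Z$, the function $t-a$ is the product of $\prod_g(s-s(gx))$ and a unit. This unit has constant absolute value on the circle $|s|=|s(x)|$. Evaluating at the Gauss point of the circle, we get
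$$
v\Big(\frac{t-a}{a}\Big)=\sum_{g\in G_Z}v\Big(\frac{s-s(gx)}{s(x)}\Big)
$$
on the whole circle. At a point where the largest summand is $\theta'$, the sum equals $\varphi(\theta')$, by the ultrametric inequality. Since $\varphi$ is an increasing bijection of $\R_{\geq0}$, the preimage of $D(a,|a|e^{-\varphi(\theta)})$ in $Z$ is the union of the discs $|s-s(gx)|<|s(x)|e^{-\theta}$. The discs centred at $x$ and $gx$ are equal if and only if $l_g(\rho)>\theta$. They have the same boundary point if and only if $l_g(\rho)\geq\theta$. The three assertions follow.
\end{proof}

\sset\subsubsection{}\label{subsec_breaks}
By lemma \ref{lem_discs}(ii), the function $b$ depends only on $X$. We denote it $b_X$, or $b_F$ for a local system. The map $\varphi$ is the Herbrand function, so lemma \ref{lem_discs}(i) identifies the upper ramification groups with the monodromy groups of discs. In particular, when $F$ has finite length $d$, our $b_F$ is the largest of the break functions $f_1\leq\dots\leq f_d$ of \cite[\S3.3]{Ram2}.

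We call $F$ {\em pure} if all its breaks equal $b_F$; that is, $M^{H_Z}=0$ whenever $b_F>0$ on $J$. The groups of lemma \ref{lem_discs}(i) are $p$-groups, and $p\in\Lambda^\times$, so taking invariants under them is exact. Consequently:
\begin{itemize}
\item if $F$ is an extension of $F''$ by $F'$, then $b_F=\max(b_{F'},b_{F''})$;
\item there is no non-zero morphism between pure local systems with different functions $b$.
\end{itemize}

\sset\subsubsection{}\label{subsec_family}
We now put the discs of lemma \ref{lem_discs} in a family. Let $\rho_1<\rho_2$ be ordinary elements of $\Gamma$, and $A:=A([\rho_1,\rho_2])$. Let $X'$ be a component of $\pi^{-1}A$, and $\bar X:=X'/N$ a finite quotient, with $N\in\cN$ as in lemma \ref{lem_finite-quot}. Let $\beta$ be an affine function with rational slope and constant term in $\Gamma$, such that
$$
\beta(\rho_i)\geq b(\rho_i)\qquad\text{for $i=1,2$.}
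$$
Let $n$ be the denominator of the slope, and $Y\to\bar X$ the base change of the map $\tau\mapsto t=\tau^n$. Then $Y$ is finite \'etale over a closed annulus with coordinate $\tau$, so it is a smooth affinoid curve. A suitable monomial in $\tau$ gives a unit $\lambda$ on $Y$ with
$$
|\lambda|=|t|\cdot e^{-\beta(v(t))}\leq|t|.
$$
The following lemma is a form of Dwork's transfer principle.

\begin{lemma}\label{lem_transfer}
Let $u$ be the coordinate of $D(0,1)$. There exists a morphism $\sigma:Y\times D(0,1)\to\bar X$ with $t\circ\sigma=t+\lambda u$, whose restriction to $u=0$ is the projection $Y\to\bar X$.
\end{lemma}
\begin{proof}
Since $\bar X\to A$ is finite \'etale, there is a unique formal solution
$$
\cO(\bar X)\to\cO(Y)[[u]]\qquad h\mapsto\sum_{i\geq0}c_i(h)u^i.
$$
Let $y\in Y(K)$ lie above one of the two boundary circles of $A$. By lemma \ref{lem_discs}(ii), $\bar X$ has a section over $D(t(y),|\lambda(y)|)$ through the image of $y$. The series $\sum_ic_i(h)(y)u^i$ is the expansion of $h$ along this section, so $|c_i(h)(y)|\leq\|h\|$ (sup norm). By the maximum principle, $\|c_i(h)\|\leq\|h\|$ for every $i$. Hence the series converge on $Y\times D(0,1)$.
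\end{proof}

\begin{corollary}\label{cor_convex}
The function $b$ extends to a convex function on $I$. For every $a\in A(I)(K)$, the torsor $X$ is trivial over $D(a,|a|e^{-b(v(a))})$.
\end{corollary}
\begin{proof}
By lemma \ref{lem_transfer}, $\bar X$ is trivial over $D(a,|a|e^{-\beta(v(a))})$ for every $a\in A(K)$; hence so is $X$. On $[\rho_1,\rho_2]$, the infimum of the allowed functions $\beta$ is the chord of $b$. By lemma \ref{lem_discs}(ii), $b$ is therefore convex on the dense set of ordinary elements of $\Gamma$. This gives the first assertion. For the second, let $\rho_1$ and $\rho_2$ tend to $v(a)$.
\end{proof}

\subsection{Rigidity of the last ramification group}
For an affinoid $W$, let $\cO(W)^\circ$ be its ring of power-bounded functions, and $\tilde W$ its canonical reduction. A {\em formal fibre} of $W$ is the preimage of a closed point of $\tilde W$; it is an open subset. We shall use Bosch's theorem \cite[Satz 6.1]{Bos}: {\em the formal fibres of a reduced equidimensional $K$-affinoid space are connected.}

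\sset\subsubsection{}\label{subsec_rigid}
Let $B:=\{|1+u|=1\}$, an affinoid containing $D(0,1)$, and let $\zeta$ be its Gauss point. Let $Y$ be a smooth affinoid curve, $\bar G$ a finite group, $W\to Y\times B$ a $\bar G$-torsor, and $\sigma$ a section of $W$ over $Y\times D(0,1)$. For $y\in Y(K)$, let $w_y$ be the boundary point of the disc $\sigma(\{y\}\times D(0,1))$ in the fibre $W_y$. It lies above $\zeta$. For $f\in\cO(W_y)$, the value $|f(w_y)|$ is the supremum of the absolute values of the coefficients of the series $f(\sigma(y,u))$.

\begin{proposition}\label{prop_rigid}
In the situation of \eqref{subsec_rigid}, the stabilizer of $w_y$ in $\bar G$ depends only on the reduction $\tilde y\in\tilde Y$ of $y$.
\end{proposition}
\begin{proof}
Fix $y_0\in Y(K)$.

\begin{claim}
The points $g\sigma(y_0,0)$, for $g\in\bar G$, have distinct reductions in $\tilde W$.
\end{claim}
\begin{pfclaim}
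The formal fibre containing one of these points lies in the region $|u|<1$. This region is the disjoint union of the open subsets $g\sigma(Y\times D(0,1))$. By Bosch's theorem, the formal fibre meets only one of them.
\end{pfclaim}

Choose $h\in\cO(W)^\circ$ whose reduction separates these points. Set
$$
P(T):=\prod_{g\in\bar G}(T-h\circ g)\in\cO(Y\times B)^\circ[T]
\qquad
h_g:=h\circ g\circ\sigma\in\cO(Y)^\circ[[u]].
$$
Evaluating the coefficients of $h_g$ at $\tilde y_0$, we get pairwise distinct series $\tilde h_g\in k[[u]]$.

Now let $y\in Y(K)$ be any point with $\tilde y=\tilde y_0$. The specialization $P_y\in\cO(B)^\circ[T]$ has reduction
$$
\tilde P=\prod_g(T-\tilde h_g)\in k[u,(1+u)^{-1}][T]
$$
which is separable. So $h$ generates the \'etale algebra of the fibre of $W_y$ over $\zeta$. By Hensel's lemma, the points $w$ of that fibre correspond bijectively to the monic irreducible factors $Q$ of $\tilde P$ over $k(u)$. If $Q^\sharp\in\cO(B)^\circ[T]$ lifts the factor attached to $w$, then $|Q^\sharp(h)(w)|<1$.

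For $w=gw_y$, this inequality implies that all the coefficients of the series $Q^\sharp(h_g(y,u))$ have absolute value $<1$, so $Q(\tilde h_g)=0$. Thus the factor attached to $gw_y$ is the minimal polynomial of $\tilde h_g$. We conclude that $gw_y=w_y$ if and only if $\tilde h_g$ and $\tilde h_1$ are conjugate over $k(u)$. This condition does not involve $y$.
\end{proof}

\begin{theorem}\label{th_normal}
Let $X\to A(I)$ be a connected $G$-torsor, and suppose that $b_X$ is affine on the open interval $I$. Then all the groups $H_Z$ are equal to a single normal subgroup $H$ of $G$. Moreover:
\begin{enumerate}
\item If $b_X\neq0$, then $H$ is a non-trivial finite $p$-group.
\item If $b_X=0$, then $G=H$ is cyclic of order $n$ prime to $p$, and $X$ becomes trivial on the Kummer covering $t=s^n$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $b:=b_X$ is affine and non-negative, it is either zero or everywhere positive. Let $x\in X(K)$ and $a:=t(x)$. By corollary \ref{cor_convex}, there is a sheet through $x$ over $D(a,|a|e^{-b(v(a))})$. Let $H_x$ be the stabilizer of its boundary point. This is a finite group, and $H_{gx}=gH_xg^{-1}$. By lemma \ref{lem_discs}(iii), $H_x=H_Z$ when $x\in Z$. So the first assertion, and with it (i), follows from:

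\begin{claim}
$H_x=H_{x'}$ for all $x,x'\in X(K)$.
\end{claim}
\begin{pfclaim}
Join $x$ to $x'$ by a path. Choose $A$ as in \eqref{subsec_family} so that the path lies above $A^\circ:=A(]\rho_1,\rho_2[)$, and let $X'$ be the component of $\pi^{-1}A$ containing it. By lemma \ref{lem_finite-quot}, we may choose $N\in\cN$ so that $H_x\cup H_{x'}$ injects into the Galois group $\bar G$ of $\bar X=X'/N$.

Apply \eqref{subsec_family} with $\beta:=b$. If $b>0$ we have $|\lambda|<|t|$, and if $b=0$ we take $\lambda:=t$. In both cases $(y,u)\mapsto t(y)+\lambda(y)u$ is a morphism $Y\times B\to A$. Let $W$ be the pullback of $\bar X$ along it. Lemma \ref{lem_transfer} gives a section of $W$ over $Y\times D(0,1)$. If $y\in Y(K)$ lies above the image of $x$, then $W_y$ is a subdomain of $\bar X$, and the stabilizer of $w_y$ is the image of $H_x$ in $\bar G$. The same holds for $x'$.

The map $Y\to\bar X$ is finite and flat, hence open and closed. So the images of $x$ and $x'$ lift to points $y,y'$ of one connected component of the preimage of $A^\circ$ in $Y$. Now $A^\circ$ is a formal fibre of $A$, and $Y$ is finite over $A$. That preimage is therefore a disjoint union of formal fibres of $Y$. It follows that $\tilde y=\tilde y'$, and proposition \ref{prop_rigid} yields the claim.
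\end{pfclaim}

(ii): We show that $G_\xi\subset H$ for every point $\xi\in X$. If $\pi(\xi)$ lies in a disc $D(a,|a|)$, then $G_\xi=1$, by corollary \ref{cor_convex}. If $\pi(\xi)$ is the boundary point of such a disc, then $G_\xi$ is one of the $H_x$. Otherwise $v(t(\xi))\notin\Gamma$, so $\xi$ lies in one of the annuli $Z$, and $G_\xi\subset G_Z=H$.

Hence $X/H\to A(I)$ is a connected topological covering, so $G=H$. By \eqref{subsec_ramif}, this group is cyclic of order $n$ prime to $p$. Over each closed annulus, $X$ is then obtained by extracting an $n$-th root of a unit $ct^mz$ with $|z-1|<1$. Since $cz$ is an $n$-th power, the last assertion follows.
\end{proof}

\begin{corollary}\label{cor_split}
Let $F$ be a local system on $A(I)$ such that $b_F$ is affine and non-zero. Then $F=F'\oplus F''$ on the whole of $A(I)$, where $F'\neq0$ is pure with $b_{F'}=b_F$, and $b_{F''}<b_F$ at every ordinary point.
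\end{corollary}
\begin{proof}
The element $|H|^{-1}\sum_{h\in H}h$ is a central idempotent of $\Lambda[G]$. Its kernel and its image in $M$ define $F'$ and $F''$.
\end{proof}

\section{Local monodromy on the punctured disc}\label{chap_local}

\subsection{Break decomposition}\label{sec_break}
We now consider torsors and local systems on punctured discs. ``Near the origin'' means on some smaller punctured disc.

\begin{definition}
A torsor $X$ has {\em bounded ramification} if $b_X(\rho)=O(\rho)$ for $\rho\to+\infty$.
\end{definition}

By lemma \ref{lem_discs} and corollary \ref{cor_convex}, this means that for some $N$, the torsor is trivial over $D(a,|a|^N)$ for every sufficiently small $a\in K^\times$. The condition is therefore inherited by quotient torsors, and by subquotients, direct sums, tensor products, internal Hom's and scalar extensions of local systems.

\begin{remark}\label{rem_compare}
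For the sheaves considered in \cite{Ram2}, the Swan conductor at the origin is the limit of the slopes of the convex function $\delta_F=f_1+\dots+f_d$ (see \cite[\S3.3]{Ram2}). We have $b_F\leq\delta_F\leq d\cdot b_F$. So the Swan conductor is finite exactly when $F$ has bounded ramification in our sense, and it vanishes exactly when $b_F$ is bounded for $\rho\to+\infty$.
\end{remark}

\sset\subsubsection{}\label{subsec_ramified}
If $\chara K=0$, a {\em ramified covering} will mean a map $\phi_n:s\mapsto t=s^n$. If $\chara K=p$, it will mean a map $t=\phi(s)$, given near $s=0$ by a convergent series with $\phi(0)=0$ and non-zero derivative $\phi'\in K[[s]]$. Ramified coverings are stable under composition.

For small $a$, both $|\phi(a)|$ and $|\phi'(a)|$ are monomials in $|a|$. If $N$ is large, $\phi$ maps $D(a,|a|^N)$ isomorphically onto $D(\phi(a),|\phi'(a)|\cdot|a|^N)$ for all small $a$. Hence $X$ has bounded ramification if and only if $\phi^*X$ does.

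\begin{proposition}\label{prop_affine}
If a local system $F$ has bounded ramification, then $b_F(\rho)$ is affine for large $\rho$.
\end{proposition}
\begin{proof}
Say that the stalk $M$ has $d$ generators. The slopes of $b_F$ are non-decreasing and bounded above. So it suffices to show that they lie in $\frac1{d!}\Z$.

Let $J$ be an ordinary interval on which $b_F>0$, and let $Z$ be as in \eqref{subsec_ramif}. The direct summand $M/M^{H_Z}$ of $M$ is non-zero. By Nakayama's lemma there is a residue field $\kappa$ of $\Lambda$ with $V:=(M/M^{H_Z})\otimes_\Lambda\kappa\neq0$. This is a representation of $G_Z$ of dimension $\leq d$, with $V^{H_Z}=0$. Its Swan conductor is thus $\dim V$ times the slope of $b_F$ (\cite[Cor.8.4]{Hu2}).

By Huber's Hasse-Arf theorem \cite[Th.4.1]{Hu2}, the Swan class function of $G_Z$ is a virtual character. Hence that conductor is an integer. This also applies when $\chara\kappa>0$, because the Swan class function is supported on a $p$-subgroup, and every Brauer character is the restriction of a virtual character.
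\end{proof}

\begin{theorem}\label{th_break}
Let $F$ be a local system with bounded ramification. Near the origin there is a unique finite decomposition
$$
F=\bigoplus_{(r,c)\in\Q_{\geq0}\times\Gamma}F(r,c)
$$
in which each non-zero $F(r,c)$ is pure, with break function $\rho\mapsto r\rho+c$.
\end{theorem}
\begin{proof}
By proposition \ref{prop_affine}, we may assume that $b_F$ is affine. If it vanishes, $F$ is pure. Otherwise apply corollary \ref{cor_split}, and repeat with $F''$. The process stops, since the number of non-zero terms in a direct sum decomposition of a given noetherian module is bounded. Uniqueness follows from \eqref{subsec_breaks}.
\end{proof}

Summing over $c$, we recover the main theorem of \cite[\S3.2]{Ram2}.

\subsection{Modules of rank one}\label{sec_rank-one}
We write additively the classes of torsors under an abelian group. Clearly $b_{T+T'}\leq\max(b_T,b_{T'})$, with equality wherever $b_T\neq b_{T'}$. For $\rho\in\Gamma$ with $\rho>0$, set $A_\rho:=A([0,\rho])$. If $T$ has bounded ramification, then after rescaling $t$ it is defined on every $A_\rho$, and there are $N\in\N$ and $C\in\R$ with
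\set\begin{equation}\label{eq_bound}
b_T(\rho)\leq N\rho+C\qquad\text{for all $\rho\geq0$.}
\end{equation}
If the group of $T$ is isomorphic to $\Q_p/\Z_p$, then $T$ has finite order on each $A_\rho$, by lemma \ref{lem_finite-quot}.

\sset\subsubsection{}\label{subsec_log}
Suppose that $\chara K=0$. The logarithm makes $D(1,1)$ a $\mu_{p^\infty}$-torsor over the affine line. Let $\cL\La f\Ra$ be its pullback along an analytic function $f$. Its class is additive in $f$. It is trivial if and only if $f=\log z$ for a function $z$ with $|z-1|<1$; for instance, if $f$ is constant or $|f|<|p|^{1/(p-1)}$. If it is trivial on $D(a,R)$, Cauchy's estimate for $z$ gives
\set\begin{equation}\label{eq_cauchy}
|f'(a)|\leq1/R.
\end{equation}
From these two criteria we get, for $f\in t^{-1}K[t^{-1}]$ of degree $m\geq1$ in $t^{-1}$:
\set\begin{equation}\label{eq_degree}
b_{\cL\La f\Ra}(\rho)=m\rho+O(1)\qquad(\rho\to+\infty).
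\end{equation}
In particular, this $\cL\La f\Ra$ is non-trivial on every punctured disc.

\begin{lemma}\label{lem_abelian-0}
Suppose that $\chara K=0$, and let $T$ be a $\mu_{p^\infty}$-torsor with bounded ramification. Then $\phi_n^*T\simeq\cL\La f\Ra$ near the origin, for some $n\geq1$ and $f\in s^{-1}K[s^{-1}]$.
\end{lemma}
\begin{proof}
By Kummer theory, the restriction of $T$ to $A_\rho$ is given by an element $t^mz\otimes p^{-j}$ of $\cO(A_\rho)^\times\otimes\Q_p/\Z_p$, with $|z-1|<1$. The class of $mp^{-j}$ in $\Q_p/\Z_p$ does not depend on $\rho$. After a ramified covering, we may assume that it vanishes and that \eqref{eq_bound} holds. Then $T\simeq\cL\La g_\rho\Ra$ on $A_\rho$, with $g_\rho:=p^{-j}\log z$. Write
$$
g_\rho=g_\rho^++g_\rho^-\qquad g_\rho^-=\sum_{i\geq1}a_i(\rho)t^{-i}
$$
where $g^+_\rho$ is analytic on the closed unit disc.

Applying \eqref{eq_cauchy} on the circle $v(t)=\rho$, we get $|ia_i(\rho)|e^{i\rho}\leq e^{N\rho+C}$. Fix $\rho_0<\rho$. Since $|i|^{-1}\leq i$, the sup norm of $a_i(\rho)t^{-i}$ on $A_{\rho_0}$ is at most
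$$
i\cdot e^{N\rho_0+C}\cdot e^{-(i-N)(\rho-\rho_0)}.
$$
So the sum of the terms with $i>N$ tends to $0$ on $A_{\rho_0}$, for $\rho\to+\infty$.

Next, for $\rho<\rho'$ we have $g_\rho-g_{\rho'}=\log w$ on $A_\rho$, with $|w-1|<1$. By \eqref{eq_cauchy} again, $|i(a_i(\rho)-a_i(\rho'))|\leq e^{-i\rho}$. Hence each $a_i(\rho)$ has a limit $a_i$, and $g^-_\rho$ converges to $f:=\sum_{i=1}^Na_it^{-i}$, uniformly on each $A_{\rho_0}$.

Finally, factor $w=w_+w_-$ with $|w_\pm-1|<1$, where $w_+$ is a series in $t$, and $w_-$ is a series in $t^{-1}$ with constant term $1$. Then $g^+_\rho-g^+_{\rho'}=\log w_+$. So the torsor $T^+:=\cL\La g^+_\rho\Ra$ on the closed unit disc is independent of $\rho$. On $A_{\rho_0}$ we have $T-T^+-\cL\La f\Ra=\cL\La g_\rho^--f\Ra$, which is trivial for large $\rho$. As $\rho_0$ is arbitrary, $T=T^++\cL\La f\Ra$. Since $T^+$ is trivial near the origin, the lemma follows.
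\end{proof}

\sset\subsubsection{}\label{subsec_witt}
Suppose now that $\chara K=p$. For $j\geq0$, consider the equation $\mathrm{Frob}(z)-z=(x,0,\dots,0)$ in Witt vectors of length $j+1$. It defines a torsor under $p^{-j-1}\Z/\Z$ on the affine line with coordinate $x$. Let $\cW_j$ be the induced $\Q_p/\Z_p$-torsor, and $\cW_j\La f\Ra$ its pullback along $f$. We have $p\cW_{j+1}=\cW_j$ and $p\cW_0=0$, and $\cW_0\La f\Ra$ is additive in $f$. For $i\in\Z$ prime to $p$ we have
\set\begin{equation}\label{eq_witt}
b_{\cW_j\La at^{-i}\Ra}(\rho)=p^j\cdot\max(0,i\rho-v(a)).
\end{equation}
Indeed, $x=at^{-i}$ maps each disc $D(c,\theta|c|)$ with $\theta\leq1$ isomorphically onto $D(x(c),\theta|x(c)|)$, so it suffices to consider $\cW_j$. Over $|x|\leq1$ it has \'etale reduction, so it is trivial on every open unit disc. Over $|x|>1$, a component is a punctured disc, whose coordinate is a uniformizer of the corresponding extension of $\F_p((1/x))$. By \eqref{subsec_ramif}, the highest break there is $\log|x|$ times the last upper break of this extension. The latter is $p^j$, by the Schmid-Witt formula (see \cite{Gar}).

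\begin{lemma}\label{lem_abelian-p}
Suppose that $\chara K=p$, and let $T$ be a $\Q_p/\Z_p$-torsor with bounded ramification.
\begin{enumerate}
\item $T$ has finite order near the origin.
\item If $pT=0$, then $T\simeq\cW_0\La f\Ra$ near the origin, for some $f\in t^{-1}K[t^{-1}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $A_\rho$, a torsor killed by $p$ has the form $\cW_0\La g\Ra$. In the Laurent series $g$ we may drop the constant term and the terms of norm $<1$, and replace $at^{pi}$ by $a^{1/p}t^i$. By induction on the order, the restriction of $T$ to $A_\rho$ is therefore a finite sum
\set\begin{equation}\label{eq_sum}
\sum_{j\geq0}\ \sum_{p\nmid i}\cW_j\La a_{ij}(\rho)t^{-i}\Ra
\end{equation}
in which only $j=0$ occurs if $pT=0$. The slopes $ip^j$ are pairwise distinct. So on $[0,\rho]$ the highest break of such a sum is the maximum of the functions \eqref{eq_witt}.

Fix $\rho_0<\rho$. If $ip^j>N$, then \eqref{eq_bound} gives
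$$
p^j\big(i\rho_0-v(a_{ij}(\rho))\big)\leq N\rho+C-(N+1)(\rho-\rho_0).
$$
This is negative for large $\rho$. Then all the terms of \eqref{eq_sum} with $ip^j>N$ are trivial on $A_{\rho_0}$.

\begin{claim}\label{cl_negative}
Let $T'$ be a $\Q_p/\Z_p$-torsor which, on every $A_{\rho_0}$, is a sum \eqref{eq_sum} involving only negative $i$. Then $T'$ is trivial near the origin.
\end{claim}
\begin{pfclaim}
The function $b_{T'}$ has slope $\leq-1$ wherever it is positive, so it vanishes for large $\rho$. By theorem \ref{th_normal}(ii), the monodromy group near the origin has order prime to $p$.
\end{pfclaim}

(i): If $p^m>N$, claim \ref{cl_negative} applies to $p^mT$.

(ii): For $\rho<\rho'$, the difference of the two sums \eqref{eq_sum} is trivial on $A_\rho$. Hence $v(a_{i0}(\rho)-a_{i0}(\rho'))\geq i\rho$. So for $0<i\leq N$ prime to $p$, the coefficient $a_{i0}(\rho)$ has a limit $a_i$. With $f:=\sum a_it^{-i}$, claim \ref{cl_negative} applies to $T-\cW_0\La f\Ra$.
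\end{proof}

\begin{proposition}\label{prop_finite}
If $G$ is finite, every $G$-torsor $X$ with bounded ramification becomes trivial near the origin after a ramified covering.
\end{proposition}
\begin{proof}
If $\chara K=0$, every finite \'etale covering of a punctured disc is, near the origin, a disjoint union of Kummer coverings. This is the Riemann existence theorem (\cite{Lut}, \cite[Th.2.4.3]{Ram1}).

If $\chara K=p$, we argue by induction on $|G|$. By proposition \ref{prop_affine}, applied to the regular representation over $\Q$, we may assume that $b_X$ is affine. We may also assume that $X$ is connected and $G\neq1$. If $G$ has a proper normal subgroup $G'\neq1$, apply the inductive hypothesis first to $X/G'$, and then to the resulting $G'$-torsor. If $G$ is simple, theorem \ref{th_normal} shows that either a Kummer covering trivializes $X$, or $G\simeq\Z/p\Z$. In the latter case $X$ is given near the origin by $z^p-z=f(t)$, with $f$ as in lemma \ref{lem_abelian-p}(ii). A local parameter above $t=0$, on the normalization of this algebraic curve, gives the required covering.
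\end{proof}

\sset\subsubsection{}\label{subsec_psi}
When $\chara K=0$, call a character $\psi:\mu_{p^\infty}\to\Lambda^\times$ {\em primitive} if $\psi(\omega)-1\in\Lambda^\times$ for every $\omega\neq1$. By Hensel's lemma, such a character exists if $\Lambda$ is artinian and local with algebraically closed residue field. We denote by $\cL_\psi\La f\Ra$ the local system of rank one deduced from $\cL\La f\Ra$ by means of $\psi$. The letter $\psi$ always denotes a primitive character.

\begin{proposition}\label{prop_rank-one}
Let $\Lambda$ be an algebraically closed field, and $F$ a local system of rank one with bounded ramification. After a ramified covering and near the origin, $F$ is constant if $\chara K=p$, and is isomorphic to some $\cL_\psi\La f\Ra$ with $f\in s^{-1}K[s^{-1}]$ if $\chara K=0$.
\end{proposition}
\begin{proof}
The group $\Lambda^\times/\mu_{p^\infty}(\Lambda)$ has no $p$-torsion. So the torsor under this group deduced from $F$ has highest break $0$, and it is trivialized by a Kummer covering (theorem \ref{th_normal}(ii)). We may thus assume that the monodromy group of $F$ lies in $\mu_{p^\infty}(\Lambda)$. Now apply lemma \ref{lem_abelian-0}, or else lemma \ref{lem_abelian-p}(i) and proposition \ref{prop_finite}.
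\end{proof}

\subsection{The Levelt-Turrittin decomposition}\label{sec_main}
We first reduce to rank one, and then split the extensions.

\begin{proposition}\label{prop_triangular}
Let $\Lambda$ be an algebraically closed field, and $F$ a local system with bounded ramification. After a ramified covering and near the origin, $F$ is a successive extension of local systems of rank one.
\end{proposition}
\begin{proof}
The number of Jordan-H\"older factors is bounded by the rank, and it cannot decrease when we shrink the disc or pass to a ramified covering. Make this number maximal, and replace $F$ by one of the factors. Then $F$ stays irreducible under these two operations, and we have to show that it has rank one.

By proposition \ref{prop_affine}, we may assume that the highest break of $\mathscr{E}nd(F)$ is affine. Let $X$ be the connected $G$-torsor attached to $F$, with $G\subset\mathrm{GL}(M)$. The monodromy group of $\mathscr{E}nd(F)$ is the image $G_1$ of $G$ in $\mathrm{PGL}(M)$. Suppose that $G_1\neq1$. In both cases of theorem \ref{th_normal}, $G_1$ has a finite normal subgroup $H\neq1$.

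The preimage $E$ of $H$ in $\mathrm{SL}(M)$ is finite, maps onto $H$, and is normalized by $G$. So the centralizer $G_0$ of $E$ in $G$ is a normal subgroup of finite index. By proposition \ref{prop_finite}, a ramified covering $\phi$ trivializes $X/G_0$ near the origin. Then $E$ commutes with the monodromy of the irreducible local system $\phi^*F$. By Schur's lemma $E$ consists of scalars, contradicting $H\neq1$. Hence $G$ consists of scalars, and $F$ has rank one.
\end{proof}

\sset\subsubsection{}\label{subsec_adapted}
Suppose that $\chara K=0$, and let $\Phi\subset t^{-1}K[t^{-1}]$ be a finite set. Call a punctured disc {\em adapted to $\Phi$} if, on it, the highest breaks of the $\cL\La f-f'\Ra$, for $f\neq f'$ in $\Phi$, are positive affine functions whose graphs are pairwise equal or disjoint. By \eqref{eq_degree} and proposition \ref{prop_affine}, every sufficiently small punctured disc is adapted to $\Phi$.

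\begin{lemma}\label{lem_splitting}
Let $\Lambda$ be artinian and local, with residue field $\kappa$ and a primitive character $\psi$. On a punctured disc adapted to $\Phi$, let $F$ be a successive extension of local systems $\cL_\psi\La f\Ra\otimes\kappa$ with $f\in\Phi$. Then on the same punctured disc there is a decomposition, unique and functorial in $F$:
$$
F=\bigoplus_{f\in\Phi}\cL_\psi\La f\Ra\otimes F_f\qquad\text{with $b_{F_f}=0$.}
$$
\end{lemma}
\begin{proof}
We argue by induction on the length. After twisting $F$ and translating $\Phi$, we may assume that one Jordan-H\"older factor is constant. By \eqref{subsec_breaks}, $b_F$ is the maximum of the highest breaks of the factors, so it is affine. If it vanishes, we are done. Otherwise write $F=F'\oplus F''$ as in corollary \ref{cor_split}. We have $F'\neq0$, and also $F''\neq0$, since $F'$ has no constant factor. The inductive hypothesis applies to both summands.

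For $f'\neq f$, the local system $\cL_\psi\La f'-f\Ra\otimes F_{f'}$ is zero or pure with positive break. So uniqueness and functoriality follow from \eqref{subsec_breaks}.
\end{proof}

We come to our main result. Recall that $\Lambda$ is an arbitrary noetherian $\Z[1/p]$-algebra.

\begin{theorem}\label{th_main}
Let $F$ be a local system of $\Lambda$-modules on a punctured disc.
\begin{enumerate}
\item Suppose that $\chara K=p$. Then $F$ has bounded ramification if and only if $\phi^*F$ is constant near the origin, for some ramified covering $\phi$.
\item Suppose that $\chara K=0$. Then $F$ has bounded ramification if and only if there exist $n\geq1$ and $f_1,\dots,f_m\in s^{-1}K[s^{-1}]$ such that, near the origin, $F$ becomes constant on the covering
$$
t=s^n,\qquad\log z_1=f_1(s),\quad\dots,\quad\log z_m=f_m(s).
$$
\item Suppose that $\chara K=0$, and let $\psi:\mu_{p^\infty}\to\Lambda^\times$ be a primitive character. Then $F$ has bounded ramification if and only if, for some $n\geq1$, there is an isomorphism near the origin
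$$
\phi_n^*F\simeq\bigoplus_{f\in s^{-1}K[s^{-1}]}\cL_\psi\La f\Ra\otimes_\Lambda M_f
$$
where the $M_f$ are $\Lambda$-modules of finite type, almost all zero.
\end{enumerate}
\end{theorem}
\begin{proof}
The conditions are sufficient, by \eqref{subsec_ramified} and \eqref{eq_degree}. Conversely, suppose that $F$ has bounded ramification.

\begin{claim}\label{cl_artinian}
The theorem holds if $\Lambda$ is artinian and local, with algebraically closed residue field $\kappa=\Lambda/\fm$.
\end{claim}
\begin{pfclaim}
Apply propositions \ref{prop_triangular} and \ref{prop_rank-one} to the $\fm^iF/\fm^{i+1}F$. After a ramified covering and near the origin, $F$ is a successive extension of constant sheaves if $\chara K=p$, and of sheaves $\cL_\psi\La f\Ra\otimes\kappa$ if $\chara K=0$. In the first case $b_F=0$, by \eqref{subsec_breaks}. In the second case lemma \ref{lem_splitting} applies. By theorem \ref{th_normal}(ii), a further Kummer covering makes $F$, respectively all the $F_f$, constant. This proves (i) and (iii), and (iii) implies (ii).
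\end{pfclaim}

For general $\Lambda$, primary decomposition shows that the map $M\to\bigoplus_\fp M_\fp/\fp^jM_\fp$ is injective for large $j$, where $\fp$ runs over the finitely many associated primes of $M$. Each $\Lambda_\fp/\fp^j\Lambda_\fp$ has a faithfully flat extension $\Lambda(\fp)$ of the type considered in claim \ref{cl_artinian} (\cite[Ch.0, 10.3.1]{EGA}). We obtain an embedding
\set\begin{equation}\label{eq_embed}
F\hookrightarrow\bigoplus_\fp F\otimes_\Lambda\Lambda(\fp).
\end{equation}
Applying the claim successively to the summands, we find one covering of the required form on which they are all constant. Then $F$ is constant on it as well. This proves (i) and (ii).

(iii): By (ii), $\phi_n^*F$ is given near the origin by an action on $M$ of the monodromy group $T\subset(\mu_{p^\infty})^m$ of the product of the $\cL\La f_i\Ra$. Let $T_j$ be the $p^j$-torsion subgroup of $T$. Since $\psi$ is primitive, $M$ is the direct sum of its eigenspaces for the characters $\psi\circ\chi$, with $\chi:T_j\to\mu_{p^\infty}$. These decompositions refine one another as $j$ grows, and they stabilize because $M$ is noetherian. So $M$ is a finite direct sum of submodules on which $T$ acts through characters $\psi\circ\chi$, with $\chi:T\to\mu_{p^\infty}$.

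As $\mu_{p^\infty}$ is divisible, each $\chi$ extends to $(\mu_{p^\infty})^m$. It is therefore given by $(z_i)\mapsto\prod_iz_i^{c_i}$ for some $c_i\in\Z_p$. The same formula identifies the torsor deduced from $\chi$ with $\cL\La\sum_ic_if_i\Ra$, and (iii) follows.
\end{proof}

\subsection{Applications: break zero and canonical extensions}\label{sec_appl}
In this section $\chara K=0$. By remark \ref{rem_compare}, the following statement contains the conjecture of \cite[\S3.3]{Ram2}.

\begin{corollary}\label{cor_zero}
Let $F$ be a local system on a punctured disc, such that $b_F(\rho)$ is bounded for $\rho\to+\infty$. Then, near the origin, $F$ becomes constant on a Kummer covering.
\end{corollary}
\begin{proof}
By \eqref{eq_embed}, we may assume that $\Lambda$ has a primitive character. The map $\phi_n$ sends $D(a,\theta|a|)$ into $D(a^n,\theta|a|^n)$ for $\theta\leq1$, so the highest break of $\phi_n^*F$ is bounded too. By \eqref{eq_degree}, only $f=0$ can occur in theorem \ref{th_main}(iii).
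\end{proof}

\sset\subsubsection{}
Fix a primitive character $\psi$. The group $\hat\Z(1):=\varprojlim\mu_n$ acts on
$$
\cP:=\bigcup_{n\geq1}t^{-1/n}K[t^{-1/n}].
$$
Let $\cC$ be the tensor category of graded $\Lambda$-modules of finite type $M=\bigoplus_{f\in\cP}M_f$, endowed with an action of $\hat\Z(1)$ which factors through a finite quotient and satisfies $\gamma M_f=M_{\gamma f}$.

Given such an $M$, take $n$ sufficiently divisible, and set $s:=t^{1/n}$. The local system $\bigoplus_f\cL_\psi\La f\Ra\otimes M_f$ is defined for all $s\neq0,\infty$, and it is $\mu_n$-equivariant. So it descends along $\phi_n$ to a local system $\mathscr F(M)$ on $\G_m^{\mathrm{an}}$, which does not depend on $n$.

\begin{corollary}\label{cor_category}
The functor sending $M$ to the germ of $\mathscr F(M)$ at the origin is a tensor equivalence from $\cC$ to the category of germs of local systems with bounded ramification. In particular, there is an exact tensor functor which extends every such germ to a local system on $\G_m^{\mathrm{an}}$ that becomes constant near $\infty$ on a Kummer covering.
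\end{corollary}
\begin{proof}
The functor $\mathscr F$ is exact, and it respects tensor products because $\cL\La f\Ra$ is additive in $f$. Each $\cL\La f\Ra$ is trivial near $s=\infty$, where $f$ is small.

For $f\neq f'$, the torsor $\cL\La f'-f\Ra$ is non-trivial on every punctured disc. Since $\psi$ is primitive, every morphism of germs $\cL_\psi\La f\Ra\otimes M_f\to\cL_\psi\La f'\Ra\otimes M'_{f'}$ vanishes. For $f=f'$, these morphisms are the linear maps $M_f\to M'_f$. By descent, the functor is fully faithful. The same computation shows that a descent datum along $\phi_n$, on the germ of $\bigoplus_f\cL_\psi\La f\Ra\otimes M_f$, is an action of $\mu_n$ on $\bigoplus_fM_f$ with $\gamma M_f=M_{\gamma f}$. So theorem \ref{th_main}(iii) gives essential surjectivity.
\end{proof}

The punctured disc of lemma \ref{lem_splitting} does not depend on the length of $F$. This allows us to pass to $\ell$-adic coefficients, such as the ring of integers of the completion of $\Q_\ell(\mu_{p^\infty})$.

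\begin{corollary}\label{cor_adic}
Let $(\Lambda,\fm)$ be a complete noetherian local $\Z[1/p]$-algebra with a primitive character $\psi$. Let $(F_j\mid j\geq1)$ be a projective system of local systems of $\Lambda/\fm^j$-modules on a punctured disc, with $F_{j+1}/\fm^jF_{j+1}=F_j$. Suppose that $F_1$ has bounded ramification. Then there exist $n\geq1$, a finite set $\Phi\subset s^{-1}K[s^{-1}]$ and a punctured disc, all independent of $j$, on which we have compatible decompositions
$$
\phi_n^*F_j=\bigoplus_{f\in\Phi}\cL_\psi\La f\Ra\otimes F_{f,j}
$$
where each $F_{f,j}$ becomes constant on a Kummer covering of degree prime to $p$.
\end{corollary}
\begin{proof}
Choose $n$, $\Phi$ and a punctured disc adapted to $\Phi$, on which $\phi_n^*F_1$ decomposes as in theorem \ref{th_main}(iii). Each $\fm^iF_j/\fm^{i+1}F_j$ is a quotient of a finite direct sum of copies of $F_1$. So lemma \ref{lem_splitting} applies to every $\phi_n^*F_j$, and we conclude by theorem \ref{th_normal}(ii).
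\end{proof}

\begin{remark}
(i)\ \ Theorem \ref{th_break} fails without bounded ramification, and corollary \ref{cor_split} fails if $b_F$ is not affine. Take $\Lambda:=\bar\F_\ell$ and $L:=\cL_\psi\La f\Ra$, where $f$ is an entire function of $t^{-1}$ which is not a polynomial. By \eqref{eq_cauchy}, $b_L$ is eventually positive and changes slope infinitely often. Let $A$ be a closed annulus with ordinary ends, on which $b_L>0$. Then $H^0(A,L)=H^2(A,L)=0$. By Huber's Euler characteristic formula \cite[Cor.10.3]{Hu2}, $\dim H^1(A,L)$ is the increase of the slope of $b_L$ across $A$.

Cover a small punctured disc by a chain of such annuli, each containing a change of slope, with none in the overlaps. On each of them choose a non-split extension of $\Lambda$ by $L$. These extensions split on the overlaps, so they glue. The resulting local system has the two distinct breaks $0$ and $b_L$, and they cannot be separated on any punctured disc.

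(ii)\ \ Theorem \ref{th_main} fails if $\Lambda$ is not noetherian. Choose $a_i\in K$ tending to $0$ and linearly independent over $\Q_p$. On each closed annulus, almost all the $\cL\La a_i/t\Ra$ are trivial. Together they therefore define a local system of rank one over $\prod_{i\in\N}\bar\F_\ell$, which has bounded ramification. But a covering as in theorem \ref{th_main}(ii) trivializes $\cL\La a_i/t\Ra$ only if $a_is^{-n}\in\Z_pf_1+\dots+\Z_pf_m$, and this can happen for only finitely many $i$.
\end{remark}

\end{document}
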